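# Cancellation of semiorthogonal components, Wahl singularities, and deformations of derived categories from Fano to canonically polarized varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dubrovin Conjecture compares a deformation invariant of a smooth projective variety $X$, its quantum cohomology, with the category $D^b(X)$. We show that the deformation class of $D^b(X)$ does not determine even the sign of the canonical class.

In the first part, we prove a cancellation theorem for deformations of smooth and proper dg categories. In the second part, we show that smoothing a Wahl singularity preserves, after blow-ups, the deformation class of the derived category of the minimal resolution, for a natural class of surfaces with $p_g=0$. Thus all Dolgachev surfaces, and the surfaces of general type of Lee and Park, become equivalent to rational surfaces.

In the last part, we combine the two results. We connect the derived category of a Fano variety with semisimple quantum cohomology, through smooth and proper families, to that of a canonically polarized variety whose quantum product is the cup product.

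## 1. Introduction

**1.1 Background.** Dubrovin [Du] conjectured that a Fano variety $X$ has generically semisimple quantum cohomology if and only if $D^b(X)$ has a full exceptional collection. Bayer [Ba] proposed to remove the Fano assumption. The refined versions [GGI, CDG] express the Stokes and central connection matrices of the quantum differential equation through such a collection. See [HKLS, LLYZ] for recent progress.

Quantum cohomology is constant in smooth projective families, and full exceptional collections extend to nearby fibres [Hu, BOR]. Cotti [Co] tested the refined conjecture against deformations: he proved its quantitative part for all Hirzebruch surfaces, which share the monodromy data of two Fano surfaces.

**1.2 The Main Problem.** The category $D^b(X)$ has more deformations than $X$. Call two smooth and proper dg categories *deformation equivalent* if they are joined by a finite chain of smooth and proper families of dg categories over smooth connected curves.

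**Main Problem:** *to determine which varieties can occur in the deformation class of the derived category of a Fano variety with semisimple quantum cohomology.*

A variety with ample or anti-ample canonical class is determined by its derived category [BO]. Semisimplicity is also very restrictive: it forces the quantum square of the point class to be non-zero, and hence the variety to be rationally connected. One might therefore expect the deformation class to contain only varieties close to being Fano. We show that it can contain the opposite extreme.

**1.3 Main results.** The Craighero–Gattazzo surface is simply connected, with $p_g=0$, $K^2=1$ and ample canonical class [DW, RTU].

**Theorem 1.1.** *Let $S$ be the Craighero–Gattazzo surface and $Y$ a del Pezzo surface of degree $1$. There is $t\ge1$ such that $D^b(S^n)$ and $D^b(Y^n)$ are deformation equivalent for all sufficiently large multiples $n$ of $t$.*

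**Corollary 1.2.** *There are a Fano variety $X$ and a canonically polarized variety $X'$ with deformation equivalent derived categories such that:*

1. *$X$ has a full exceptional collection and generically semisimple quantum cohomology;*
2. *all primary genus zero Gromov–Witten invariants of $X'$ of non-zero degree vanish.*

In particular, the version of Dubrovin Conjecture which asks for a full exceptional collection only up to deformation of the category is false. No deformation invariant of $D^b(X)$ detects whether $X$ is Fano, uniruled, or of general type.

The phenomenon starts in dimension two. Write $\mathrm{Bl}_kX$ for a blow-up of a surface $X$ in $k$ points. By a *Lee–Park surface* we mean a $\mathbb Q$-Gorenstein smoothing of a projective rational surface $W$ with only Wahl singularities, such that $H^2(W,T_W)=0$ and the smooth locus $W^\circ$ satisfies $H_1(W^\circ,\mathbb Z)=0$. The surfaces of general type of [LP] are examples.

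**Theorem 1.3.** *Let $S$ be a Lee–Park surface, a Dolgachev surface, or the Craighero–Gattazzo surface. For all large $k$, the categories $D^b(\mathrm{Bl}_kS)$ and $D^b(\mathrm{Bl}_{k+9-K_S^2}\mathbb P^2)$ are deformation equivalent.*

These results neither prove nor disprove Dubrovin Conjecture itself: we do not claim that $S^n$ has a full exceptional collection. We also give no bound for $n$.

**1.4 Cancellation.** Blowing up destroys the ampleness of $\pm K$, so the exceptional objects added in Theorem 1.3 have to be removed. They do not persist along the chain of deformations, and one cannot simply take their orthogonal. Theorem 3.1 overcomes this. If two categories become deformation equivalent after gluing one copy of a category $\mathcal D$ in *some* way, then they do so after gluing two copies of $\mathcal D$ in *any* way. A high tensor power contains enough such copies of its own components.

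**1.5 Earlier work.** Barlow and Dolgachev surfaces can carry exceptional collections of maximal length [BBKS, CL], and a rational surface can contain a phantom [Kr]. These results show that Euler forms do not separate the two kinds of surfaces, but they do not connect the categories. Theorem 1.1 has a topological predecessor in [CLB], where powers of a canonically polarized surface and of a del Pezzo surface are shown to be diffeomorphic.

The families attached to Wahl singularities come from [Ha1, KKS, Ka, TU]. The idea of joining components of different varieties across a singular degeneration appears in Kuznetsov–Shinder [KS]. The rank and degree formalism of Section 5 is that of [Ku2, HT]. The construction in Theorem 3.1 was suggested by the Bondal–Kuznetsov example [Ku1] and by Efimov's embedding theorem [Ef].

**1.6 Plan of the paper.** Section 2 introduces marked categories. Section 3 proves the cancellation theorem and applies it to tensor powers. Section 4 shows that a change of marking is a torsion obstruction. Section 5 treats surfaces and proves Theorem 1.3. Section 6 proves Theorem 1.1 and Corollary 1.2. Appendix A derives the family used in Section 5 from [TU].

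## 2. Deformations of marked categories

### 2.1 Notations and conventions

We work over $\mathbb C$. Outside Appendix A, a *category* is a smooth, proper, pretriangulated, idempotent complete dg category. A *family* is such a category over the ring $R$ of functions on a smooth connected affine curve $B$.

We write $\mathrm{Hom}$ for complexes of morphisms and $\chi$ for the Euler form. In a semiorthogonal decomposition $\langle\mathcal A,\mathcal B\rangle$ we have $\mathrm{Hom}(\mathcal B,\mathcal A)=0$. The category of a point is $\mathbf p$. We call a category *directed* if it has a full exceptional collection.

The following facts hold over $\mathbb C$ and over $R$; see [KL, Or2, Pe].

* Functors $\mathcal A\to\mathcal B$ are the objects of $\mathcal A^{op}\otimes\mathcal B$, and they have both adjoints.
* Components of semiorthogonal decompositions are smooth and proper. Decompositions can be mutated, and they commute with base change.
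* A category $\langle\mathcal A,\mathcal B\rangle$ is determined by its gluing functor $\Phi\colon\mathcal A\to\mathcal B$, where $\mathrm{Hom}(a,b)=\mathrm{Hom}(\Phi a,b)$. Every functor occurs.

### 2.2 Markings

Two objects of $\mathcal C$ are *algebraically equivalent* if they are joined by a chain of objects of categories $\mathcal C\otimes R$. Scaling the connecting morphism shows that the middle term of a triangle is equivalent to the sum of the outer terms. Hence the equivalence classes form a quotient $N(\mathcal C)$ of $K_0(\mathcal C)$. This group carries the form $\chi$ and is additive on semiorthogonal decompositions.

A *lattice* is a free abelian group of finite rank with a unimodular bilinear form $\chi$, not necessarily symmetric. We write $\Lambda=\langle\Lambda_1,\dots,\Lambda_r\rangle$ for a direct sum with $\chi(\Lambda_j,\Lambda_i)=0$ when $j>i$.

**Definition 2.1.** A *$\Lambda$-marking* of $\mathcal C$ is an isometry $\Lambda\cong N(\mathcal C)$. A marking of a family $\mathscr C$ is a homomorphism $\Lambda\to K_0(\mathscr C)$ which induces a marking of every closed fibre. We write $\mathcal C\sim\mathcal C'$ for the equivalence relation on $\Lambda$-marked categories generated by marked families and marked equivalences.

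**Definition 2.2.** A functor is *elementary* if it is a finite direct sum of functors $\mathrm{Hom}(A,-)\otimes A'$. A category $\mathcal D$ is *Tate* if the identity has the same class in $K_0(\mathcal D^{op}\otimes\mathcal D)$ as an elementary functor.

The class of Tate categories contains $\mathbf p$. It is closed under components, gluing and tensor products, as one sees by composing with inclusions and projections.

If $\mathcal C,\mathcal D$ are marked and $\mathcal D$ is Tate, external products generate $K_0(\mathcal C\otimes\mathcal D)$. Non-degeneracy of $\chi$ then gives $N(\mathcal C\otimes\mathcal D)=N(\mathcal C)\otimes N(\mathcal D)$. Thus tensoring with a marked Tate category preserves $\sim$.

**Lemma 2.3.** *Let $\mathcal C,\mathcal D$ be marked.*

1. *Every homomorphism $N(\mathcal D)\to N(\mathcal C)$ is induced by an elementary functor, unique up to algebraic equivalence. Such a functor also exists for marked families.*
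2. *If $\mathcal C$ or $\mathcal D$ is Tate, every functor $\mathcal D\to\mathcal C$ is algebraically equivalent to an elementary one.*

*Proof.* Elementary functors define a map $N(\mathcal D)\otimes N(\mathcal C)\to N(\mathcal D^{op}\otimes\mathcal C)$. Its composition with the map to $\mathrm{Hom}(N(\mathcal D),N(\mathcal C))$ is bijective by unimodularity. In families, use objects representing the markings. For (2), compose the functor with the identity of the Tate category. ∎

### 2.3 Gluing

**Lemma 2.4.** *Let $\Lambda=\langle\Lambda_1,\dots,\Lambda_r\rangle$, and let $\mathcal C_i$ be $\Lambda_i$-marked categories, all but at most one of them Tate. There is a $\Lambda$-marked category $\langle\mathcal C_1,\dots,\mathcal C_r\rangle_\Lambda$ with these marked components. Its $\sim$-class depends only on the decomposed lattice and on the $\sim$-classes of the $\mathcal C_i$.*

*Proof.* By induction we may take $r=2$. The form on $\Lambda_1\times\Lambda_2$ prescribes the homomorphism induced by the gluing functor. By Lemma 2.3 such a functor exists, and any two choices are joined by families of functors. These give marked families of glued categories.

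If one component moves in a chain of marked families, glue each family along an elementary functor. At a common fibre of two consecutive families, join the two elementary functors by Lemma 2.3(1). ∎

We write $\oplus$ for orthogonal sums, and $\mathcal D^{[r]}$ for a list of $r$ copies of $\mathcal D$. An *exceptional extension* of $\mathcal C$ is a category $\langle\mathbf p^{[r]},\mathcal C\rangle_\Sigma$.

A mutation replaces one component by an equivalent category. Its effect on the sublattices and markings depends only on the lattice. We may therefore perform the same mutations on two categories with the same decomposed lattice.

## 3. The cancellation theorem

### 3.1 Exchanging one component for two

**Theorem 3.1.** *Let $\mathcal C,\mathcal C'$ be $\Lambda$-marked and let $\mathcal D$ be a marked Tate category. Suppose that $\langle\mathcal D,\mathcal C\rangle_\Sigma\sim\langle\mathcal D,\mathcal C'\rangle_\Sigma$ for one lattice $\Sigma=\langle N(\mathcal D),\Lambda\rangle$. Then*
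$$\langle\mathcal D,\mathcal D,\mathcal C\rangle_\Theta\sim\langle\mathcal D,\mathcal D,\mathcal C'\rangle_\Theta$$
*for every lattice $\Theta=\langle N(\mathcal D),N(\mathcal D),\Lambda\rangle$.*

*Proof.* **Step 1: a construction.** Let $\mathscr E$ be a family and $X,Y,Z\colon\mathcal D\otimes R\to\mathscr E$ arbitrary $R$-linear functors, represented by dg functors. Define a family $\mathscr T=\langle S_0\mathcal D,S_1\mathcal D,\mathscr E\rangle$ by adjoining two copies of $\mathcal D\otimes R$, with
$$
\begin{aligned}
\mathrm{Hom}(S_0d,S_1d')&=\mathrm{Hom}(d,d')\oplus\mathrm{Hom}(Xd,Zd'),\\
\mathrm{Hom}(S_0d,c)&=\mathrm{Hom}(Xd\oplus Yd,c),\\
\mathrm{Hom}(S_1d,c)&=\mathrm{Hom}(Zd\oplus Yd,c).
\end{aligned}
$$
A pair $(h,f)$ in the first line acts through $f\oplus Y(h)\colon Xd\oplus Yd\to Zd'\oplus Yd'$.

Put $a=(\mathrm{id},0)\colon S_0d\to S_1d$ and $b=(\mathrm{id},0)\colon S_1d\to Zd$. Then $ba=0$, so we have a functor
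$$\widetilde Zd=[\,S_0d\xrightarrow{a}S_1d\xrightarrow{b}Zd\,].$$

We claim that $\widetilde Z$ is fully faithful. Abbreviate $H=\mathrm{Hom}(d,d')$ and $(X,Z)=\mathrm{Hom}(Xd,Zd')$, and similarly for $Y,Z$. The complex $\mathrm{Hom}(\widetilde Zd,\widetilde Zd')$ is the total complex of
$$H_0\oplus H_1\oplus(Z,Z)\longrightarrow\big(H\oplus(X,Z)\big)\oplus\big((Z,Z)\oplus(Y,Z)\big)\longrightarrow(X,Z)\oplus(Y,Z),$$
where $H_i=\mathrm{Hom}(S_id,S_id')=H$. The kernel of the projection onto $H_1$ is the sum of four cones of identity maps, those of $H$, $(Z,Z)$, $(X,Z)$ and $(Y,Z)$. So this projection is a quasi-isomorphism. It is left inverse to the map induced by $\widetilde Z$, which proves the claim.

Consequently the left orthogonal $\mathscr E^\sharp={}^\perp(\widetilde Z\mathcal D)\subset\mathscr T$ is a family, and its formation commutes with passing to fibres.

**Step 2: markings.** Let $z\colon N(\mathcal D)\to\Sigma$ and $\sigma_0,\sigma_1\colon N(\mathcal D)\to\Theta$ be the inclusions. By unimodularity there are homomorphisms $y\colon N(\mathcal D)\to\Lambda$ and $x\colon N(\mathcal D)\to\Sigma$ such that, for all $c\in\Lambda$ and all $d,d'$,
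$$
\begin{aligned}
\chi_\Sigma(zd+yd,c)&=\chi_\Theta(\sigma_1d,c),\\
\chi_\Sigma(xd+yd,c)&=\chi_\Theta(\sigma_0d,c),\\
\chi(d,d')+\chi_\Sigma(xd,zd')&=\chi_\Theta(\sigma_0d,\sigma_1d').
\end{aligned}
$$
Suppose that $\mathscr E$ is $\Sigma$-marked and that $X,Y,Z$ induce $x,y,z$. Then the lattice of each fibre of $\mathscr T$ contains $\Theta$ isometrically, with complement $zN(\mathcal D)$. The class of $\widetilde Zd$ is $\tilde zd=\sigma_0d-\sigma_1d+zd$.

Since $\chi(yd,zd')=0$, the formulas above give $\chi(\Theta,\tilde zd')=0$. Thus the lattice equals $\langle\tilde zN(\mathcal D),\Theta\rangle$, and projection to $\mathscr E^\sharp$ gives a $\Theta$-marking of this family.

**Step 3: the two ends.** For $\mathcal E=\langle\mathcal D,\mathcal C\rangle_\Sigma$, take $Z$ to be the inclusion and choose $Y$ with values in $\mathcal C$. Then $(Y,Z)$ is acyclic and $H\to(Z,Z)$ is a quasi-isomorphism. Hence $S_0\mathcal D$, $S_1\mathcal D$ and $\mathcal C$ are left orthogonal to $\widetilde Z\mathcal D$. Together with $\widetilde Z\mathcal D$ they generate, so
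$$\mathcal E^\sharp=\langle S_0\mathcal D,S_1\mathcal D,\mathcal C\rangle_\Theta .$$
The same holds for $\mathcal C'$.

Now choose $X,Y,Z$ on each family of the given chain, by Lemma 2.3. At the ends and at common fibres, the different choices are algebraically equivalent. Join them by families of functors with constant target. Applying $\sharp$ to the resulting chain proves the theorem. ∎

**Corollary 3.2.** *If $\langle\mathcal D^{[r]},\mathcal C\rangle\sim\langle\mathcal D^{[r]},\mathcal C'\rangle$ for one lattice, then $\langle\mathcal D^{[s]},\mathcal C\rangle\sim\langle\mathcal D^{[s]},\mathcal C'\rangle$ for every $s\ge2r$ and every lattice.*

*Proof.* Exchange the leftmost old copy for two new ones. Choose them orthogonal to the remaining old copies, and with the desired Euler pairings with each other, with $\Lambda$, and with the new copies already introduced. Move them past the old copies, and repeat $r$ times. Add any further copies by Lemma 2.4. ∎

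### 3.2 Stable equivalence

**Definition 3.3.** Two $\Lambda$-marked Tate categories are *stably equivalent*, written $\mathcal C\approx\mathcal C'$, if $\langle\mathbf p^{[r]},\mathcal C\rangle_\Sigma\sim\langle\mathbf p^{[r]},\mathcal C'\rangle_\Sigma$ for some $r$ and $\Sigma$.

**Lemma 3.4.** *The relation $\approx$ is an equivalence relation. It is preserved by gluing the same Tate category to both sides, with the same lattice. A common directed component can be cancelled.*

*Proof.* By Corollary 3.2 we may always use the orthogonal sum with a large number of points. This gives transitivity and, with Lemma 2.4, compatibility with gluing. For cancellation, mutate the directed component to the left. ∎

### 3.3 Tensor powers

**Theorem 3.5.** *Let $\mathcal P\approx\mathcal P'$. Assume that $\mathcal P$ contains an exceptional pair and that $\mathcal P'$ is directed. Then $\mathcal P^{\otimes n}\sim\mathcal P'^{\otimes n}$ for all large $n$.*

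*Proof.* Let $r$ be as in Definition 3.3. Tensor that equivalence with a marked Tate category $\mathcal D$ and apply Corollary 3.2. Using mutations and Lemma 2.4, we obtain the following rule.

$(*)$ In a decomposition with Tate components, a component $\mathcal P\otimes\mathcal D$ can be replaced by $\mathcal P'\otimes\mathcal D$ without changing the $\sim$-class, provided that $2r$ other components are equivalent to $\mathcal D$.

Take $n\ge2r+2$. It suffices to prove $\mathcal P\otimes\mathcal G\sim\mathcal P'\otimes\mathcal G$ for $\mathcal G=\mathcal P^{\otimes a}\otimes\mathcal P'^{\otimes b}$ with $a+b=n-1$.

Write $\mathcal P=\langle\mathbf p,\mathbf p,\mathcal Q\rangle$, and let $\rho\ge2$ be the rank of its lattice. Then $\mathcal G$ decomposes into categories $\mathcal Q^{\otimes j}$, $0\le j\le a$, with multiplicities
$$m_j=\binom aj2^{a-j}\rho^b.$$
We have $m_j\ge n-1\geq 2r+1$ whenever $j<a$ or $j=0$. Accordingly, $\mathcal P\otimes\mathcal G$ has $m_j$ components $\mathcal P\otimes\mathcal Q^{\otimes j}$.

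If $a\ge1$, first replace the components with $j=a$. Rule $(*)$ applies, because each of the $m_{a-1}$ components $\mathcal P\otimes\mathcal Q^{\otimes(a-1)}$ contains a copy of $\mathcal Q^{\otimes a}$.

Then replace the remaining components one at a time. For each of them there are $m_j-1\ge2r$ others with the same $j$. Each of these contains a copy of $\mathcal Q^{\otimes j}$, whether or not it has been replaced, since both $\mathcal P$ and $\mathcal P'$ contain an exceptional object. The final category is $\sim\mathcal P'\otimes\mathcal G$ by Lemma 2.4. ∎

## 4. Changes of marking

For a $\Lambda$-marked category $\mathcal R$ and an isometry $g\in O(\Lambda)$, let $\mathcal R^g$ denote $\mathcal R$ with its marking precomposed with $g$. Thus $(\mathcal R^g)^h=\mathcal R^{gh}$.

### 4.1 Commutators

**Lemma 4.1.** *If $\mathcal C,\mathcal C'$ are directed and $\Lambda$-marked, then $\mathcal C\oplus\mathcal C'\approx\mathcal C'\oplus\mathcal C$ as $(\Lambda\oplus\Lambda)$-marked categories.*

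*Proof.* Let $\gamma_1,\gamma_2$ be an exceptional basis of a rank two lattice with $\chi(\gamma_1,\gamma_2)=1$. Glue $\mathcal C$ and $\mathcal C'$ on $\langle\Lambda\otimes\gamma_1,\Lambda\otimes\gamma_2\rangle$. Three left mutations act by
$$(\gamma_1,\gamma_2)\to(\gamma_2-\gamma_1,\gamma_1)\to(\gamma_2,\gamma_2-\gamma_1)\to(-\gamma_1,\gamma_2).$$
They restore the decomposition of the lattice and exchange the two categories. A shift removes the sign. So $\langle\mathcal C,\mathcal C'\rangle\sim\langle\mathcal C',\mathcal C\rangle$ on this lattice.

Now use an exceptional basis $\gamma_1,\gamma_2,\gamma_3$ with $\chi(\gamma_1,\gamma_2)=\chi(\gamma_2,\gamma_3)=1$ and $\chi(\gamma_1,\gamma_3)=0$. We obtain
$$\langle\mathcal C,\mathcal C,\mathcal C'\rangle\sim\langle\mathcal C,\mathcal C',\mathcal C\rangle\sim\langle\mathcal C',\mathcal C,\mathcal C\rangle .$$
Cancel the middle component of the first and last terms by Lemma 3.4. ∎

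**Lemma 4.2.** *For a directed $\Lambda$-marked category $\mathcal R$, the set of $g$ with $\mathcal R^g\approx\mathcal R$ is a subgroup containing the commutator subgroup of $O(\Lambda)$.*

*Proof.* Changing the marking on both sides preserves $\approx$, so this set is a subgroup. Lemma 4.1 gives $\mathcal R^g\oplus\mathcal R\approx\mathcal R\oplus\mathcal R^g$. Changing the second marking by $h$ gives $\mathcal R^g\oplus\mathcal R^h\approx\mathcal R\oplus\mathcal R^{gh}$. The left side is symmetric in $g,h$ up to $\approx$, again by Lemma 4.1. Cancelling $\mathcal R$, we get $\mathcal R^{gh}\approx\mathcal R^{hg}$. ∎

### 4.2 Rational surfaces

Let $X$ be a smooth projective surface with $p_g=0$ and $H_1(X,\mathbb Z)=0$. The map $(\mathrm{rk},c_1,\chi)$ identifies $N(X):=N(D^b(X))$ with $\mathbb Z\oplus\mathrm{Pic}\,X\oplus\mathbb Z$. Indeed, its kernel on $K_0(X)$ consists of zero-cycles of degree zero. By Riemann–Roch and Poincaré duality, $N(X)$ is a lattice.

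For the rest of this section put $\mathcal R=D^b(\mathrm{Bl}_l\mathbb P^2)$ with $l\ge10$, marked by the identity of $\Lambda=N(\mathcal R)$.

**Proposition 4.3.** *After multiplying $g\in O(\Lambda)$ on the left by the action of an autoequivalence, which does not change $\mathcal R^g$, we have $\mathcal R^{g^t}\approx\mathcal R$ for some $t\ge1$.*

*Proof.* The isometry $g$ commutes with the Serre operator $s$, and $(s-1)^2x=\mathrm{rk}(x)K^2[\mathrm{pt}]$ with $K^2<0$. Hence $g[\mathrm{pt}]=\pm[\mathrm{pt}]$. After a shift, $g$ fixes $[\mathrm{pt}]$ and preserves the rank.

Write $g[\mathcal O]=[L]+c[\mathrm{pt}]$ with $L$ a line bundle. Its Euler square is $1+2c$, so $c=0$. After tensoring with $L^{-1}$, the isometry $g$ fixes $V=\mathbb Q[\mathrm{pt}]+\mathbb Q[\mathcal O]+\mathbb Q[\omega]$ pointwise.

Let $M$ be the space of classes with Chern character $(0,c_1,0)$ and $K\cdot c_1=0$. Then $\Lambda_{\mathbb Q}=V\oplus M$, orthogonally in both directions. The form on $M$ is symmetric of signature $(l-1,1)$.

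The isometries of $\Lambda\oplus\Lambda$ which fix $V\oplus V$ pointwise thus form an arithmetic lattice in $O(2l-2,2)$. This group has a simple Lie algebra of real rank two. So the lattice has property (T), and its abelianization is finite [BHV]. Therefore some power $g^t\oplus1$ is a product of commutators. Lemma 4.2 gives $\mathcal R^{g^t}\oplus\mathcal R\approx\mathcal R\oplus\mathcal R$, and we cancel $\mathcal R$. ∎

**Theorem 4.4.** *Let $\mathcal C$ be Tate and $\mathcal C'$ directed, marked by the same lattice. Suppose that they have exceptional extensions, with the same decomposed lattice $\Lambda$, which are $\sim\mathcal R^g$ and $\sim\mathcal R$ respectively. Then $\mathcal C^{\otimes t}\approx\mathcal C'^{\otimes t}$ for some $t\ge1$.*

*Proof.* Normalize $g$ and choose $t$ as in Proposition 4.3. For Tate categories with the same lattice, write
$$\mathcal A\approx_j\mathcal A'\quad\text{if}\quad\mathcal A\oplus\mathcal R\approx\mathcal A'\oplus\mathcal R^{g^j}.$$
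Changing the last marking by a power of $g$ shows that the indices add when two such relations are composed. By Lemma 3.4 they also add under gluing, and common directed components can be cancelled. If $t\mid j$, then $\approx_j$ implies $\approx$.

Lemma 4.1 says that $\mathcal R^g\approx_1\mathcal R$. Hence $\mathcal C\approx_1\mathcal C'$. Let $\rho$ be the rank of $N(\mathcal C)$. We prove by induction that
$$\mathcal C^{\otimes n}\approx_{n\rho^{n-1}}\mathcal C'^{\otimes n}.$$

Put $\mathcal D=\mathcal C^{\otimes(n-1)}$. The induction hypothesis provides directed categories $\mathcal F,\mathcal F^+$, of ranks $f$ and $f+\rho^{n-1}$, with $\langle\mathcal F,\mathcal D\rangle\sim\mathcal F^+$. By additivity,
$$\langle\mathcal C\otimes\mathcal F,\mathcal C\otimes\mathcal D\rangle\sim\mathcal C\otimes\mathcal F^+\approx_{f+\rho^{n-1}}\mathcal C'\otimes\mathcal F^+\sim\langle\mathcal C'\otimes\mathcal F,\mathcal C'\otimes\mathcal D\rangle .$$
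Also $\mathcal C\otimes\mathcal F\approx_f\mathcal C'\otimes\mathcal F$. Substituting this and cancelling the directed category $\mathcal C'\otimes\mathcal F$ gives $\mathcal C\otimes\mathcal D\approx_{\rho^{n-1}}\mathcal C'\otimes\mathcal D$.

Finally, $\mathcal C'\otimes\mathcal D$ is glued from $\rho$ copies of $\mathcal D$, so $\mathcal C'\otimes\mathcal D\approx_{(n-1)\rho^{n-1}}\mathcal C'^{\otimes n}$. This completes the induction. Take $n=t$. ∎

## 5. Wahl singularities and derived categories of surfaces

All smooth surfaces in this section have $p_g=0$ and $H_1=0$.

### 5.1 Rank and degree

Put $v(x)=(\mathrm{rk}\,x,\,-K\cdot c_1(x))\in\mathbb Z^2$, and call the second entry the *degree*. Riemann–Roch gives
$$\chi(x,y)-\chi(y,x)=\det(v(x),v(y)).\tag{5.1}$$

Let $\mathcal C$ be marked by a lattice with a map $v$ satisfying (5.1). A word $u_1\cdots u_s$ of vectors in $\mathbb Z^2$ determines an exceptional extension $\langle u_1\cdots u_s,\mathcal C\rangle$, since (5.1) and semiorthogonality prescribe all Euler pairings. The same applies to words placed on the right.

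Mutations and shifts act on words by
$$u\,w\mapsto(T_uw)\,u,\qquad u\mapsto-u,\qquad\text{where }T_uw=w-\det(u,w)\,u .$$
We write $\simeq$ for the equivalence of words generated by these moves. The product $T_{u_1\cdots u_s}=T_{u_1}\cdots T_{u_s}$ is invariant. By Lemma 2.4, equivalent words give $\sim$-equivalent extensions, after an isometry preserving $v$.

For surfaces, write $X\sim X'$ if $D^b(X)\sim D^b(X')$ for some isometry $N(X)\cong N(X')$ preserving $v$. Put $e=(0,1)$ and $a_d=(1,d)$. Orlov's blow-up formula reads
$$D^b(\mathrm{Bl}_1X)=\langle e,D^b(X)\rangle=\langle D^b(X),e\rangle .$$
Hence the $\sim$-class of an iterated blow-up $\mathrm{Bl}_kX$ depends only on $k$ and on the $\sim$-class of $X$.

Fibres of a smooth projective family over a curve are $\sim$-equivalent: after a finite base change, a point and a basis of the Picard group extend and give a marking. The same follows for analytically deformation equivalent surfaces. Indeed, $H^2(\mathcal O)=0$, so polarizations deform and nearby fibres are connected in a Hilbert scheme of smooth surfaces.

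For $w\in\mathbb Z^2$, define $w^*\in\Lambda$ by $\chi(x,w^*)=\det(v(x),w)$ for all $x$. Put $T_\Lambda w=w-v(w^*)$.

**Lemma 5.1.** *We have $T_{\langle\Lambda_1,\Lambda_2\rangle}=T_{\Lambda_1}T_{\Lambda_2}$. An exceptional class with vector $u$ contributes $T_u$. For a surface, $T_{N(X)}=T_e^{-K_X^2}$.*

*Proof.* Let $w_2$ be $w^*$ computed in $\Lambda_2$, and let $w_1$ be $(T_{\Lambda_2}w)^*$ computed in $\Lambda_1$. By (5.1), $w^*=w_1+w_2$. This gives the first assertion, and the second is immediate.

On a surface, $e^*$ is the class of a point, and $(1,0)^*$ is the class with rank $0$, $c_1=-K$ and $\chi=0$. So $T_{N(X)}$ fixes $e$ and sends $(1,0)$ to $(1,-K^2)$. On the other hand $T_e(1,0)=(1,1)$. ∎

### 5.2 The family attached to a smoothing

A *Wahl singularity* is a cyclic quotient singularity $\frac1{n^2}(1,na-1)$ with $\gcd(n,a)=1$. Its minimal resolution has a chain of rational curves $E_1,\dots,E_m$ with $E_j^2=-b_j$. The chains $[b_1,\dots,b_m]$ are obtained from $[4]$ by iterating the operations
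$$[b_1,\dots,b_m]\mapsto[b_1+1,b_2,\dots,b_m,2],\qquad[b_1,\dots,b_m]\mapsto[2,b_1,\dots,b_{m-1},b_m+1];\tag{5.2}$$
see [KSB, §3]. The Milnor fibre of a $\mathbb Q$-Gorenstein smoothing is a rational homology ball, and the fundamental group of the link surjects onto its fundamental group.

Let $W$ be a normal projective surface with exactly one singular point, of Wahl type. Assume that
$$H^1(\mathcal O_W)=H^2(\mathcal O_W)=0,\qquad H_1(W^\circ,\mathbb Z)=0 .$$
Let $\pi\colon\widetilde W\to W$ be the minimal resolution, and $S$ a general fibre of a projective $\mathbb Q$-Gorenstein smoothing. Both surfaces have $p_g=0$ and $H_1=0$. Noether's formula gives $K_S^2=K_{\widetilde W}^2+m$.

The next result is essentially due to Tevelev and Urzúa. We derive this form of it in Appendix A.

**Proposition 5.2.** *There is a curve $D\subset W$ whose strict transform $\widetilde D$ meets the chain once, in an end component $E_m$, with the following property. Put $L_j=\mathcal O(-\widetilde D-E_m-\dots-E_{j+1})$ for $0\le j\le m$. There are decompositions*
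$$D^b(\widetilde W)=\langle L_0,\dots,L_m,\mathcal A_0\rangle,\qquad D^b(S)=\langle\mathcal H,\mathcal A_1\rangle,$$
*with $\mathcal H$ exceptional, such that $\mathcal A_0$ and $\mathcal A_1$ are fibres of a marked family along which $v$ is constant.*

Let $\beta=v(L_0)\cdots v(L_m)$ and $h=v(\mathcal H)$. Applying Lemma 5.1 to both decompositions gives
$$T_\beta=T_e^mT_h .\tag{5.3}$$

### 5.3 A relation between words

**Lemma 5.3.** *There is a word $\gamma=a_{c_0}\cdots a_{c_p}$ with $c_0\ge c_1\ge\dots\ge c_p$ such that $\beta\gamma\simeq e^mh\gamma$.*

*Proof.* Encode a word $a_{d_0}\cdots a_{d_s}$ by its last letter and its *weights* $2-(d_j-d_{j-1})$. By adjunction, $\beta$ has weights $b=[b_1,\dots,b_m]$. We have
$$a_d\,a_{d+1}\simeq e\,a_d\simeq a_{d+1}\,e .\tag{5.4}$$
Suppose a word has weights $[\dots,x,1,y,\dots]$. Apply the first relation at the weight $1$, and move $e$ to the left by the second. We obtain $e$ followed by a word with weights $[\dots,x-1,y-1,\dots]$ and the same last letter. Call this operation on weights a *contraction*.

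We claim that there is $x=[x_1,\dots,x_p]$, with all $x_i\ge2$, such that $m$ contractions take $[b,1,x]$ to $[x_1,\dots,x_{p-1},x_p+1,1]$. This is a form of a well-known identity for Wahl chains; compare [TU, §2].

For $b=[4]$ take $x=[2]$. Under the two operations (5.2), replace $x$ by $[x_1+1,x_2,\dots,x_p]$ and $[2,x_1,\dots,x_p]$ respectively. One contraction then gives the previous sequence $[b,1,x]$, with its first entry raised by one in the first case and with a $2$ prepended in the second. The claim follows by induction.

Choose $\gamma$ so that $\beta\gamma$ has weights $[b,1,x]$. Its degrees are non-increasing. After the $m$ contractions, the word ends in $a_{c_p-1}a_{c_p}\simeq a_{c_p}e$. The part between $e^m$ and this final $e$ has weights $x$ and last letter $a_{c_p}$, so it equals $\gamma$. Therefore
$$\beta\gamma\simeq e^m\gamma\,e .$$
With (5.3) this gives $T_hT_\gamma=T_\gamma T_e$. Moving $h$ through $\gamma$, we get $h\gamma\simeq\gamma h'$ with $T_{h'}=T_e$. Hence $h'=\pm e$, and $h\gamma\simeq\gamma e$. ∎

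**Lemma 5.4.** *On a blow-up of $\widetilde W$ at points outside the chain, there is an exceptional collection of line bundles $(L_0,\dots,L_m,M_0,\dots,M_p)$ with $v(M_j)=a_{c_j}$.*

*Proof.* Let $A$ be an ample line bundle on $W$. Since $L_0\cdot E_j\ge0$ for all $j$ and the singularity is rational, $R^1\pi_*L_0=0$. So for large $n$ the bundle $L_0\otimes\pi^*A^n$ has no higher cohomology. The dimension $h_n$ of its space of sections grows quadratically.

Blow up $h_n$ general points, with exceptional curves $G_i$, and put $M=\pi^*A^{-n}(\sum G_i)$. General points impose independent conditions, so $L_0\otimes M^{-1}$ is acyclic. Since $L_j/L_{j-1}=\mathcal O_{E_j}(-1)$ and $M$ is trivial on the chain, every $L_j\otimes M^{-1}$ is acyclic. The degree of $M$ is $\delta=h_n+nK_W\cdot A$. Choose $n$ with $\delta>c_0$.

Put $n_j=\delta-1-c_j$, a non-decreasing sequence of non-negative integers. Blow up further general points, with exceptional curves $F_0,\dots,F_p$ and $F'_1,\dots,F'_{n_p}$. Set
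$$M_j=M(-F_j-F'_1-\dots-F'_{n_j}).$$
Then $M_j$ has degree $c_j$. The derived pushforward of $L_i\otimes M_j^{-1}$ under these last blow-ups is $L_i\otimes M^{-1}$, which is acyclic. For $i<j$, that of $M_i\otimes M_j^{-1}$ is the ideal sheaf of one point. This is acyclic because $p_g=q=0$. ∎

**Theorem 5.5.** *In the setting of Section 5.2, $\mathrm{Bl}_{k+m}S\sim\mathrm{Bl}_k\widetilde W$ for all large $k$.*

*Proof.* It suffices to treat the number $k$ of points in Lemma 5.4. The left orthogonal of $L_0,\dots,L_m$ in $D^b(\mathrm{Bl}_k\widetilde W)$ has two decompositions,
$$\langle\mathcal A_0,e^k\rangle=\langle\gamma,\mathcal L\rangle,$$
where $\mathcal L$ is the left orthogonal of the whole collection of Lemma 5.4. By Proposition 5.2 and Lemmas 2.4 and 5.3,
$$D^b(\mathrm{Bl}_{k+m}S)=\langle e^mh,\mathcal A_1,e^k\rangle\sim\langle e^mh,\mathcal A_0,e^k\rangle=\langle e^mh\gamma,\mathcal L\rangle\sim\langle\beta\gamma,\mathcal L\rangle=D^b(\mathrm{Bl}_k\widetilde W).\qquad∎$$

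### 5.4 Proof of Theorem 1.3

Say that $X$ *dissolves* if $\mathrm{Bl}_kX\sim\mathrm{Bl}_l\mathbb P^2$ for some $k,l$. Comparing ranks gives $l=k+9-K_X^2$, and the relation persists for larger $k$. Rational surfaces dissolve.

**Lee–Park surfaces.** We use induction on the number of singular points of $W$. Since $H^2(T_W)=0$, the $\mathbb Q$-Gorenstein deformation space of $W$ is smooth, and it maps smoothly onto the product of the local deformation spaces [LP, Ha2]. Its smooth fibres near $W$ are deformation equivalent. All these deformations are projective, as $H^2(\mathcal O_W)=0$.

Fix a singular point $P$, and deform $W$ to a surface $W_1$ by keeping $P$ and smoothing the other points. The smooth locus of $W_1$ is obtained from $W^\circ$ by gluing in Milnor fibres, so it has $H_1=0$. Thus Theorem 5.5 applies to $W_1$.

Resolving $P$ along this deformation exhibits $\widetilde W_1$ as a $\mathbb Q$-Gorenstein smoothing of the surface $W'$ obtained from $W$ by resolving $P$; see [Ur, §3.2]. The smooth locus of $W'$ has $H_1=0$. The pushforward of $T_{W'}$ is $T_W$ [BW], so the Leray spectral sequence gives $H^2(T_{W'})=0$. By induction $\widetilde W_1$ dissolves. Hence so do the smoothings of $W$.

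**Dolgachev surfaces.** For coprime $p,q\geq2$, a Dolgachev surface of type $(p,q)$ is a smoothing of a rational surface $W$ with $H^2(T_W)=0$ [Ur, §4]. Here $W$ has two Wahl singularities, of indices $p$ and $q$, constructed over two nodal fibres of a rational elliptic fibration. A section meets one end of each chain.

Its class therefore generates the product $\mathbb Z/p^2\times\mathbb Z/q^2$ of the local class groups. The group $H_1(W^\circ,\mathbb Z)$ is the cokernel of the map from $\mathrm{Cl}(W)$ to this product, so it vanishes. Thus this Dolgachev surface is a Lee–Park surface. All Dolgachev surfaces of a given type are deformation equivalent [FM, Chapter I], so all of them dissolve.

**The Craighero–Gattazzo surface.** We use the following result of Rana, Tevelev and Urzúa [RTU].

**(RTU)** *The Craighero–Gattazzo surface belongs to a projective $\mathbb Q$-Gorenstein family over a smooth connected curve with a fibre $W$ whose only singularity is $\frac14(1,1)$. The resolution $\widetilde W$ is a Dolgachev surface of type $(2,3)$. It contains a smooth rational curve $\Gamma$ meeting the $(-4)$-curve transversally in one point.*

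The surface $\widetilde W$ is simply connected, and $\Gamma$ kills the meridian of the $(-4)$-curve. So $H_1(W^\circ,\mathbb Z)=0$, and Theorem 5.5 reduces this case to the previous one. ∎

## 6. Fano and canonically polarized varieties

### 6.1 Proof of Theorem 1.1

**Step 1: a Tate model of $D^b(S)$.** Apply Proposition 5.2 to the degeneration (RTU). By Lemma 2.4,
$$D^b(S)\sim\mathcal C:=\langle h,\mathcal A_0\rangle .$$
The Dolgachev surface $\widetilde W$ satisfies Bloch's conjecture [BKL] and has torsion-free Picard group. Its integral Chow motive is therefore of Lefschetz type, and the class of its diagonal in $K_0(\widetilde W\times\widetilde W)$ is a sum of external products; see [GO, §§2, 4] and [So, Corollary 4.12]. Hence $\mathcal A_0$ and $\mathcal C$ are Tate.

The line bundle $\mathcal O(\Gamma-\widetilde D)$ has degree zero on $E_1$, and
$$\mathrm{Hom}(\mathcal O(\Gamma-\widetilde D),L_1)=H^\bullet(\mathcal O(-\Gamma))=0 .$$
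Since $L_1/L_0=\mathcal O_{E_1}(-1)$, this line bundle is left orthogonal to $L_0$ as well. So it lies in $\mathcal A_0$, and $\mathcal C$ contains an exceptional pair.

**Step 2: the lattices.** For both $S$ and $Y$ we have $\mathrm{Pic}=\mathbb ZK\oplus K^\perp$. The lattice $K^\perp$ is even, unimodular and negative definite of rank $8$, hence isomorphic to $-E_8$. So there is an isometry of Picard lattices taking $K_S$ to $K_Y$.

By Riemann–Roch it induces an isometry $N(S)\cong N(Y)$ preserving $v$. We use it to mark $\mathcal C$ and $\mathcal C'=D^b(Y)$ by the same lattice.

**Step 3: powers.** Take $k\ge2$ such that $\mathrm{Bl}_kS\sim\mathrm{Bl}_kY$, as in Section 5.4. Put $\mathcal R=D^b(\mathrm{Bl}_kY)$. The isometry in this equivalence may differ from the one induced by Step 2. Thus, for some $g$,
$$\langle e^k,\mathcal C\rangle\sim\mathcal R^g,\qquad\langle e^k,\mathcal C'\rangle\sim\mathcal R .$$
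Theorem 4.4 gives $\mathcal C^{\otimes t}\approx\mathcal C'^{\otimes t}$ for some $t$. Theorem 3.5 then gives $\mathcal C^{\otimes n}\sim\mathcal C'^{\otimes n}=D^b(Y^n)$ for all large multiples $n$ of $t$.

Tensor powers of a family over its base are again families. So $D^b(S^n)=D^b(S)^{\otimes n}$ is deformation equivalent to $\mathcal C^{\otimes n}$. ∎

### 6.2 Proof of Corollary 1.2

Take $X=Y^n$ and $X'=S^n$. The surface $Y$ has a full exceptional collection and generically semisimple quantum cohomology [Ba]. Both properties pass to products, the second by the product formula for Gromov–Witten classes [Be].

For a non-zero effective curve class $\beta$ on $S$, the space $\overline{\mathcal M}_{0,0}(S,\beta)$ has virtual dimension $-K_S\cdot\beta-1<0$. Hence the genus zero Gromov–Witten classes of $S$ of non-zero degree vanish. By the product formula, so do those of $S^n$. Theorem 1.1 completes the proof. ∎

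## Appendix A. Proof of Proposition 5.2

Let $\mathcal W\to B$ be the smoothing, with $\mathcal W_0=W$. After a finite base change, we may assume that the restrictions of coherent sheaves on $\mathcal W$ span $N(S)$. Since $H_1(W^\circ,\mathbb Z)=0$, some Weil divisor generates the local class group [TU, Lemma 8.1].

We can therefore apply [TU, Theorem 1.16], which builds on [KKS, Ka]. After shrinking $B$, it gives a $B$-linear decomposition
$$D^b(\mathcal W)=\langle\mathscr P,\mathscr A\rangle,\qquad\mathscr A\subset\mathrm{Perf}(\mathcal W),$$
compatible with decompositions $D^b(\mathcal W_b)=\langle\mathscr P_b,\mathscr A_b\rangle$ of the fibres. For $b\ne0$, the category $\mathscr P_b$ is generated by Hacking's exceptional bundle [Ha1]. The category $\mathscr P_0$ is generated by $\mathcal O_W(-D)$, for a curve $D$ as in the statement.

**The special fibre.** The bundles $L_0,\dots,L_m$ form an exceptional collection, because $\mathcal O(-E_i-\dots-E_j)$ is acyclic for $i\le j$. We have $L_j/L_{j-1}=\mathcal O_{E_j}(-1)$ and $R\pi_*L_j=\mathcal O_W(-D)$.

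By [KKS, §2], the functor $R\pi_*$ is essentially surjective on bounded derived categories. Moreover, an object left orthogonal to all $\mathcal O_{E_j}(-1)$ is the pullback of a perfect complex. By adjunction it follows that $\mathscr A_0\subset\mathrm{Perf}(W)$, and that $\pi^*$ identifies $\mathscr A_0$ with $\mathcal A_0={}^\perp\langle L_0,\dots,L_m\rangle$. In particular $\mathscr A_0$ is smooth.

**Properness.** Let $G$ be the $\mathscr A$-component of a generator of $\mathrm{Perf}(\mathcal W)$. It generates $\mathscr A$, and its restrictions generate the $\mathscr A_b$. The dg algebra $\mathsf A=\mathrm{Hom}(G,G)$ is perfect over $R$, and its fibres describe the categories $\mathscr A_b$.

**Smoothness.** The category $D^b(\mathcal W)$ is smooth over $\mathbb C$ [Lu], hence so is $\mathsf A$. Let $M$ be an $\mathsf A$-module which is perfect over $R$. Smoothness over $\mathbb C$ implies that $M$ is perfect over $\mathsf A\otimes_{\mathbb C}R$. Its restriction to the diagonal of $B\times B$ is $M\oplus(M\otimes\Omega_B)[1]$. So $M$ is perfect over $\mathsf A$. The same holds for $\mathsf A^{op}$.

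Put $\mathsf A^e=\mathsf A^{op}\otimes_R\mathsf A$ and $\mathcal Z=\mathcal W\times_B\mathcal W$. Consider the functor $\mathrm{Hom}(G^\vee\boxtimes G,-)$ from $D^b(\mathcal Z)$ to $\mathsf A^e$-modules. It sends two kinds of objects to perfect modules:

* external products of perfect complexes, by the previous paragraph;
* coherent sheaves on the central fibre $W\times W$, since these give finite-dimensional modules over the smooth algebra $\mathsf A^e\otimes_R\mathbb C(0)$, which is itself perfect over $\mathsf A^e$.

The singular locus of $\mathcal Z$ lies in the central fibre, so these objects generate $D^b(\mathcal Z)$ [Or1]. Hence the image of $\mathcal O_\Delta$, which is the diagonal bimodule $\mathsf A$, is perfect. Thus $\mathscr A$ is a family.

**The marking.** Choose classes in $K_0(\mathscr A)$ which restrict to a basis of $N(\mathcal A_1)$, where $\mathcal A_1\subset D^b(S)$ is the fibre of $\mathscr A$. Their Gram matrix is constant along $B$ and unimodular. Every $N(\mathscr A_b)$, including $b=0$, is a lattice of rank $\chi_{top}(W)-1$. So the classes form a basis in every fibre.

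Finally, the rank of a perfect complex is constant along $B$. So is its degree, because $K_{\mathcal W}$ is $\mathbb Q$-Cartier. Both are preserved by $\pi^*$. Hence $v$ is constant. ∎
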